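\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{booktabs}
\usepackage{mdframed}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\calY}{\mathcal{Y}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hel}{Hel}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\upd}{upd}

\title{Dimension-Free Online Shadow Tomography\\ Against Oblivious Adversaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online shadow tomography, an algorithm holds copies of an unknown $d$-dimensional quantum state. It receives $m$ observables one at a time and must estimate each expectation to within $\eps$ before it sees the next observable. If the observables may depend on earlier answers, lower bounds from adaptive data analysis force $\widetilde\Omega(\sqrt{\min\{m,\log d\}})$ copies. If the whole list is given in advance, $\polylog(m)/\eps^2$ copies were recently shown to suffice in every dimension. We settle, up to logarithmic factors, the case in between, where the list is fixed in advance but revealed online. We show that $O(\eps^{-2}\log^{10}\frac{m}{\eps\delta})$ copies suffice for failure probability $\delta$, with no dependence on $d$. The best previous dimension-free bound was $O(\sqrt m/\eps^2)$. The polynomial cost of online shadow tomography is therefore due to adaptivity, and does not arise merely from measuring before the future observables are known.

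Our algorithm does not measure gently. We prove that the total ability of a register to predict later messages falls by at most the entropy of the outcomes read from it. A hierarchy of registers, each learning from a more sparsely used one, turns this inequality into accurate answers. The result concerns sample complexity, and the algorithm is not computationally efficient.
\end{abstract}

\section{Introduction}

A classical sample can be consulted as often as we like. Given $O(\eps^{-2}\log m)$ draws from a distribution, empirical averages answer any fixed list of $m$ bounded queries to within $\eps$. It makes no difference whether the queries arrive together or one by one. For a quantum state the distinction matters. Answering a query disturbs the copies, and an algorithm that has not seen the later queries does not know which features of the state it must preserve.

\paragraph{Shadow tomography.}
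An \emph{effect} is a matrix $E$ with $0\preceq E\preceq I$. Given copies of a $d$-dimensional state $\rho$ and effects $E_1,\ldots,E_m$, shadow tomography asks for every value $\tr(E_t\rho)$ to additive error $\eps$. Aaronson~\cite{Aar18} introduced the problem and solved it with $\widetilde O(\eps^{-4}\log^4m\log d)$ copies. He also proved a lower bound of $\Omega(\eps^{-2}\log m)$ for large $d$, and asked whether the dependence on $d$ can be removed. Jeronimo, Huang and Liu~\cite{JHL26} and, independently, Grewal, Pelecanos, Spilecki, Tang and Wright~\cite{GPSTW26} recently showed that $O(\eps^{-2}\log^2m)$ copies suffice in every dimension. Li~\cite{Li26} then obtained $O(\eps^{-2}\log^5m)$ copies in polynomial time. These algorithms are \emph{offline}: their measurements are built from the entire list.

\paragraph{The online problem.}
Much of the literature instead answers the effects as they arrive~\cite{AR19,BO24,Sin25,COPW26}. Sinha~\cite{Sin25} gave a sequential algorithm with $O(\eps^{-2}\sqrt m\log m)$ copies. The best bounds are due to Chen, O'Donnell, Pelecanos and Wright~\cite{COPW26}, who use $O(\eps^{-2}\sqrt m)$ or $\widetilde O(\eps^{-3}\log m\sqrt{\log d})$ copies, even when each effect depends on the earlier answers. In that adaptive model, $\widetilde\Omega(\sqrt{\min\{m,\log d\}})$ copies are necessary~\cite[Theorem~53]{AR19}.

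This lower bound comes from classical adaptive data analysis~\cite{HU14,SU15}. Its effects commute, and its adversary uses the answers to choose the later queries. It says nothing about a list that is fixed beforehand and merely hidden from the algorithm, which is the standard oblivious model for randomized online algorithms.

\begin{definition}[Oblivious online shadow tomography]
\label{def:model}
An online algorithm knows $m,d,\eps,\delta$ and starts with $\rho^{\otimes n}$. In round $t\in[m]$ it receives a description of an effect $E_t$, performs any quantum operation on its memory, and outputs a number $a_t$. It solves \emph{oblivious online shadow tomography} if, for every state $\rho$ and every fixed sequence $E_1,\ldots,E_m$,
\[
\Pr\big[\exists\, t\in[m]:\ |a_t-\tr(E_t\rho)|>\eps\big]\le\delta .
\]
\end{definition}

The sequence may depend on $\rho$ and on the description of the algorithm. Classically this problem needs only $O(\eps^{-2}\log m)$ samples, so any further cost is caused by measurement disturbance. Measuring all copies before the effects arrive, as classical shadows do~\cite{HKP20}, requires a number of copies polynomial in $d$ for general effects. To our knowledge, no upper bound better than the adaptive ones was known in this model. This leaves an exponential gap between $\log m$ and $\sqrt m$.

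\begin{quote}
\emph{Can a fixed sequence of $m$ observables, revealed one at a time, be estimated from $\polylog(m)$ copies of a state of arbitrary dimension?}
\end{quote}

\subsection{Our Contributions}

We answer this question affirmatively.

\begin{theorem}[Oblivious online shadow tomography]
\label{thm:main}
For all $m,d\ge1$ and $\eps,\delta\in(0,1/2)$, there is an algorithm for oblivious online shadow tomography that uses
\[
O\!\left(\frac1{\eps^2}\log^{10}\frac{m}{\eps\delta}\right)
\]
copies. The implied constant is absolute.
\end{theorem}

The bound is within logarithmic factors of the classical one. With~\cite{AR19}, it separates the oblivious and adaptive online problems exponentially. Table~\ref{tab:bounds} compares the three models.

\begin{table}[h]
\centering
\begin{tabular}{llll}
\toprule
Model & Lower bound & Previous upper bound & This paper\\
\midrule
Offline & $\Omega(\log m)$ & $O(\log^2m)$ \cite{JHL26,GPSTW26} & \\
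Online, oblivious & $\Omega(\log m)$ & $O(\sqrt m)$ \cite{COPW26} & $O(\log^{10}m)$\\
Online, adaptive & $\widetilde\Omega(\sqrt m)$ & $O(\sqrt m)$ \cite{COPW26} & \\
\bottomrule
\end{tabular}
\caption{Number of copies at constant accuracy and confidence, in unrestricted dimension.}
\label{tab:bounds}
\end{table}

The guarantee extends to limited adaptivity. We say that an analyst has \emph{$\beta$ bits of adaptivity} if, once $\rho$ and its own coins are fixed, the sequence of effects it submits takes at most $2^\beta$ values as the answers vary. The algorithm need not know these sequences or the times at which they branch.

\begin{corollary}[Bounded adaptivity]
\label{cor:adaptive}
There is an online algorithm that uses $O\big(\eps^{-2}(\beta+\log\frac1\delta)\log^{10}\frac m\eps\big)$ copies and, against every analyst with $\beta$ bits of adaptivity, answers all $m$ effects to within $\eps$ with probability at least $1-\delta$.
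\end{corollary}

We do not determine the optimal power of the logarithm, and we do not improve the offline bound. Like the algorithms of~\cite{JHL26,GPSTW26}, ours is obtained through a minimax argument and has no useful running time bound.

\subsection{Technical Overview}

By minimax, we may assume that the state and the whole sequence of effects are drawn from a known joint distribution. This does not reveal the future effects, which can be arbitrarily unpredictable and arbitrarily correlated with the state.

\paragraph{Charging disturbance to entropy.}
Earlier online algorithms either measure every effect weakly, so that the disturbance accumulates over $m$ rounds, or learn a hypothesis state, with a mistake bound that grows with $\log d$. We allow a register to be disturbed heavily and bound how often this can matter.

Suppose that a register is occasionally measured while a stream of classical messages about the unknown state arrives. Compare the information that the register holds about the state with the information that an untouched register would hold. A measurement widens this gap by at most the entropy of its outcome. If the used register predicts the next message worse than the untouched one would, then the arrival of that message narrows the gap by exactly the shortfall. The gap is never negative. Hence the \emph{total} shortfall is at most the total entropy of the outcomes (Lemma~\ref{lem:reuse}). Informally, a message that is mispredicted because of earlier damage acts as a syndrome for that damage.

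\paragraph{Where the messages come from.}
Nobody tells the algorithm the correct answers, so it must supply its own. Suppose that some procedure answers a random $p$ fraction of the rounds well. We add $r$ registers and let each answer a random $2p/r$ fraction, using the old answers as messages. Each register receives about $r/2$ messages per measurement. The rounds are sampled independently of the past, so the shortfall in an average round is only about $2/r$ times the entropy of an answer. Together the new registers answer a $2p$ fraction of the rounds. We start with a rate so small that the first procedure is rarely used at all, and reach rate one after logarithmically many doublings.

A constant-factor loss at each doubling would be fatal. We therefore ask a register to \emph{imitate} the old procedure, reproducing the joint law of its answer and an independent test of the state. The Fawzi--Renner theorem~\cite{FR15} supplies such a measurement, and the errors of the successive doublings add in Hellinger distance.

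\paragraph{From a sum of errors to every answer.}
This construction controls a sum over the rounds. Its strength is that the bound is relative. If the measurement being imitated is usually silent, then its entropy is small, and so is the damage. For a stream with $\mu$ non-silent outcomes in expectation, polylogarithmically many copies give total squared error at most a small fraction of $\mu$ (Theorem~\ref{thm:simulation}).

We apply this to a \emph{corrector}, which is silent when the current estimate agrees with an empirical count and otherwise replaces the estimate. Each corrector halves the expected number of disagreements while relaxing the tolerance slightly. After $O(\log(m/\delta))$ correctors, none remain with probability $1-\delta$. Information flows in only one direction through the hierarchy. Obliviousness ensures that it does not flow back through the choice of effects.

\paragraph{Relation to earlier techniques.}
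The minimax reduction follows Harrow and Winter~\cite{HW12} and its use in~\cite{JHL26,GPSTW26}. Choosing a number of copies by the chain rule is familiar from de Finetti theorems~\cite{BH13}, and recovery maps were brought to shadow tomography by Jeronimo, Huang and Liu~\cite{JHL26}. Li's offline algorithm~\cite{Li26} also bootstraps by doubling, in its case the strength of a pulse that acts on the whole list. It passes from summed error to simultaneous accuracy through rare alarms and a moving cutoff, and Section~\ref{sec:tomography} uses that outer scheme. A hierarchy of sample blocks with geometrically rarer corrections appears in classical adaptive data analysis in the work of Gribelyuk et al.~\cite{GLLMWYZ26}. Our contribution is the entropy accounting of Lemma~\ref{lem:reuse} and the doubling step built on it, which need no knowledge of future effects.

\section{Preliminaries}

All Hilbert spaces are finite-dimensional and all random variables take finitely many values. We write $H$ for the von Neumann entropy in nats and $I$ for mutual information. Classical variables are treated as diagonal registers. We use the chain rule, the bounds $0\le H(A\mid B)\le H(A)$ for classical $A$, and data processing: applying a channel to $B$ cannot decrease $H(A\mid B)$. In particular, the channel may be controlled by a classical part of $B$ that it retains.

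For distributions $P,P'$ on the same set, let
\[
\Hel(P,P')^2=\sum_x\big(\sqrt{P(x)}-\sqrt{P'(x)}\big)^2 .
\]
This quantity is at most $\|P-P'\|_1$ and cannot increase when we pass to marginals. We apply $\Hel$ to random variables through their laws.

\begin{theorem}[Fawzi and Renner {\cite[Theorem~5.1]{FR15}}]
\label{thm:fr}
For every state $\sigma_{ABC}$ there is a channel $\mathcal R$ from $B$ to $BC$ such that
\[
\Big\|\sqrt{\sigma_{ABC}}\,\sqrt{(\mathrm{id}_A\otimes\mathcal R)(\sigma_{AB})}\Big\|_1\ge e^{-I(A;C\mid B)/2}.
\]
\end{theorem}

\begin{lemma}[Imitating a classical variable]
\label{lem:imitate}
Let $F,Y,Z$ be classical and let $R$ be a quantum register. There are POVMs $D^f$ on $R$, one for each value $f$ of $F$, such that the outcome $Y'$ of $D^F$ satisfies
\[
\Hel\big((F,Z,Y),(F,Z,Y')\big)^2\le I(Y;Z\mid RF).
\]
\end{lemma}
\begin{proof}
Condition on $F=f$, and let $I_f$ be the value of $I(Y;Z\mid R)$ in the conditional state. Apply Theorem~\ref{thm:fr} with $(A,B,C)=(Z,R,Y)$. Let $D^f$ apply $\mathcal R$, discard $B$, and measure $C$ in the standard basis. Fidelity does not decrease under channels, so the conditional laws $P$ of $(Z,Y)$ and $P'$ of $(Z,Y')$ satisfy $\sum_x\sqrt{P(x)P'(x)}\ge e^{-I_f/2}$. Thus $\Hel(P,P')^2\le2-2e^{-I_f/2}\le I_f$. Averaging over $f$ proves the claim. For values $f$ of probability zero, choose $D^f$ arbitrarily.
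\end{proof}

The \emph{L\"uders instrument} of a POVM $\{D_y\}$ maps $\sigma$ to $\sum_y\sqrt{D_y}\,\sigma\sqrt{D_y}\otimes|y\rangle\langle y|$. The next bound is a standard consequence of the entropy inequality of Lindblad~\cite{Lin72} and Ozawa~\cite{Oza86}. We include the proof.

\begin{lemma}[Cost of one measurement]
\label{lem:cost}
Let $W$ be classical. Suppose that a L\"uders instrument applied to a register $R$ produces a register $R'$ and an outcome $Y$. Then $H(W\mid R'Y)-H(W\mid R)\le H(Y)$.
\end{lemma}
\begin{proof}
The left side equals
\[
I(W;R)-I(W;R'Y)=\big[H(R)-H(R'Y)\big]+\big[H(R'Y\mid W)-H(R\mid W)\big].
\]
The instrument is an isometry followed by dephasing of the outcome register. Dephasing cannot decrease entropy, so the first bracket is at most zero.

For any state $\sigma$, the matrix $\sqrt{D_y}\,\sigma\sqrt{D_y}$ has the same eigenvalues as $\sqrt\sigma D_y\sqrt\sigma$, and the latter matrices sum to $\sigma$. By concavity of entropy, the average entropy of the post-measurement states is at most $H(\sigma)$. Applying this for each value of $W$ gives $H(R'\mid YW)\le H(R\mid W)$. The second bracket is therefore at most $H(Y\mid W)\le H(Y)$.
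\end{proof}

\begin{lemma}[Entropy of rare outcomes]
\label{lem:rare}
Let $Y_1,\ldots,Y_m$ take values in a set $\calY$ that contains a symbol $\bot$, and let $\nu=\sum_t\Pr[Y_t\ne\bot]$. For $0<\mu\le m$ and $\ell=1+\ln(m|\calY|/\mu)$, we have $\sum_tH(Y_t)\le\ell(\nu+\mu)$.
\end{lemma}
\begin{proof}
Set $\lambda_\bot=1$ and $\lambda_y=\mu/(m|\calY|)$ for $y\ne\bot$. By Gibbs' inequality,
\[
H(Y_t)\le\mathbb E\ln\frac1{\lambda_{Y_t}}+\ln\sum_y\lambda_y\le\ell\Pr[Y_t\ne\bot]+\frac\mu m .
\]
Sum over $t$ and use $\ell\ge1$.
\end{proof}

\begin{lemma}[Crossing a gap]
\label{lem:binomial}
Let $Z,Z'\sim\Bin(b,\theta)$ be independent. For all integers $g$, $\tau\ge0$ and $h\ge3\sqrt b$,
\[
\Pr\big[|Z-g|>\tau+h,\ |Z'-g|\le\tau\big]\le\tfrac18\Pr\big[|Z-g|>\tau\big].
\]
\end{lemma}
\begin{proof}
For integers $x$, write $S(x)=\Pr[Z\ge x]$. We claim that $S(x+h)(1-S(x))\le S(x)/8$.

Let $x_0=\lceil b\theta-h/2\rceil$. The variance of $Z$ is at most $b/4$, so Chebyshev's inequality gives $1-S(x_0)\le1/9$ and $S(x_0+h)\le1/9$. If $x\le x_0$, the claim follows from $1-S(x)\le1/9$ and $S(x+h)\le S(x)$. Suppose that $x>x_0$. The binomial probabilities form a log-concave sequence, and hence so do their tail sums. Therefore $S(x+h)S(x_0)\le S(x)S(x_0+h)$, which gives $S(x+h)\le S(x)/8$.

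Taking $x=g+\tau+1$ shows that
\[
\Pr[Z>g+\tau+h]\cdot\Pr[|Z'-g|\le\tau]\le\tfrac18\Pr[Z>g+\tau].
\]
The same argument for $b-Z$ gives the corresponding bound on the lower tail. Add the two bounds.
\end{proof}

\section{Simulating a Stream of Measurements}
\label{sec:simulation}

We first bound the effect of measuring one register repeatedly. We then use this bound to simulate an online stream of measurements on few copies. The symbol $*$, which lies outside every outcome alphabet, marks a round in which no measurement is made.

\subsection{Reusing a Measured Register}

Let $W$ be a classical random variable, and let $R_0$ be a register whose state depends on $W$. Let $F_1,\ldots,F_m$ and $V_1,\ldots,V_m$ be functions of $W$ such that $F_{t+1}$ determines $(F_t,V_t)$. We think of $F_t$ as the information available in round $t$, and of $V_t$ as a message that arrives afterwards.

Fix $q\in[0,1]$. In round $t$, the register $R_{t-1}$ becomes $R_t$ as follows. With probability $q$, decided by a fresh coin, we apply the L\"uders instrument of a POVM $D_t^{F_t}$ and append the outcome to the register. Otherwise we append $*$. Each POVM may act on the whole register, including the symbols appended earlier. Let $Y'_t$ be distributed as the outcome of $D_t^{F_t}$ on $R_{t-1}$. An entropy that involves $R_t$ refers to the joint state of $W$ and the register after round $t$.

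\begin{lemma}[Total loss of predictive power]
\label{lem:reuse}
In this setting,
\[
\sum_{t=1}^m\Big[H(V_t\mid R_{t-1}F_t)-H(V_t\mid R_0F_t)\Big]\le q\sum_{t=1}^mH(Y'_t).
\]
\end{lemma}
\begin{proof}
Put $F_{m+1}=(F_m,V_m)$. For a function $F$ of $W$, define
\[
\Gamma_t(F)=H(W\mid R_tF)-H(W\mid R_0F).
\]
Clearly $\Gamma_0(F)=0$. If $F$ determines $F_t$, then $R_t$ is obtained from $R_0$ by a channel controlled by $F$, so $\Gamma_t(F)\ge0$ by data processing.

\emph{Measuring.} The coin of round $t$ is independent of $W$ and $R_{t-1}$, and it is recorded in $R_t$. Hence $H(W\mid R_tF_t)$ is the average of its values in the two cases of the coin. Apply Lemma~\ref{lem:cost} to the joint register $R_{t-1}F_t$, whose classical part $F_t$ is unchanged by the instrument. This gives
\begin{equation}
\label{eq:up}
\Gamma_t(F_t)-\Gamma_{t-1}(F_t)=H(W\mid R_tF_t)-H(W\mid R_{t-1}F_t)\le qH(Y'_t).
\end{equation}

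\emph{Receiving a message.} Suppose that $F$ determines $F_t$, and that $F'$ is a function of $W$ that determines $F$. For any register $R$, the chain rule gives $H(W\mid RF)=H(F'\mid RF)+H(W\mid RF')$. Therefore
\[
\Gamma_t(F)-\Gamma_t(F')=H(F'\mid R_tF)-H(F'\mid R_0F)\ge0,
\]
again by data processing. We use this to pass from $F_t$ to $(F_t,V_t)$ and then to $F_{t+1}$:
\begin{align}
\Gamma_t(F_t)-\Gamma_t(F_{t+1})&\ge H(V_t\mid R_tF_t)-H(V_t\mid R_0F_t)\notag\\
&\ge H(V_t\mid R_{t-1}F_t)-H(V_t\mid R_0F_t).
\label{eq:down}
\end{align}
The last step holds because $R_t$ is obtained from $R_{t-1}$ by a channel controlled by $F_t$.

Subtract \eqref{eq:down} from \eqref{eq:up} and sum over $t$. The left side telescopes to $\Gamma_m(F_{m+1})-\Gamma_0(F_1)\ge0$, which proves the lemma.
\end{proof}

The hypothesis that every $F_t$ is a function of $W$ is essential. It says that the stream does not react to the outcomes read from the register.

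\subsection{Doubling the Response Rate}

\begin{definition}[Measurement stream]
A \emph{measurement stream} consists of a random variable $X$ with a known law, a state $\omega_X$, and requests $U_1,\ldots,U_m$ that are functions of $X$. One copy of $\omega_X$ is called a \emph{block}. Each possible request $u$ specifies two POVMs on a block:
\begin{enumerate}
\item a \emph{target} $M^u$, with outcomes in an alphabet $\calY$ that contains a silent symbol $\bot$;
\item a \emph{test} $T^u$, with outcomes in some finite set.
\end{enumerate}
We write $Y_t^\star$ and $Z_t$ for the outcomes of $M^{U_t}$ and $T^{U_t}$ on two hypothetical fresh blocks. Given $X$, they are independent of each other and of everything else. They are used only in the analysis.
\end{definition}

Our goal is to produce an online answer $Y_t$ such that $(U_t,Z_t,Y_t)$ is distributed almost like $(U_t,Z_t,Y_t^\star)$. For sequences $Y,Y'$ of $\calY$-valued random variables, each jointly distributed with $X$, define
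\[
\dist(Y,Y')^2=\sum_{t=1}^m\Hel\big((U_t,Z_t,Y_t),(U_t,Z_t,Y'_t)\big)^2 .
\]
Thus $\dist$ is the Euclidean distance between two vectors of square roots of probabilities, and it satisfies the triangle inequality. Restricting these vectors to a subset of the coordinates shows that, for every set $\mathcal B$ of triples,
\begin{equation}
\label{eq:transfer}
\Big(\sum_t\Pr[(U_t,Z_t,Y'_t)\in\mathcal B]\Big)^{1/2}\le\Big(\sum_t\Pr[(U_t,Z_t,Y_t)\in\mathcal B]\Big)^{1/2}+\dist(Y,Y').
\end{equation}

The intermediate procedures answer only some rounds. We also keep track of what they would have answered in the others.

\begin{definition}[Responder]
\label{def:responder}
A \emph{$p$-responder} is an online procedure that holds some blocks, reads $U_t$ in round $t$, and emits $V_t\in\calY\cup\{*\}$. It comes with coins $C_t\in\{0,1\}$ and \emph{potential answers} $Y_t\in\calY$, defined on an extension of its probability space, such that:
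\begin{enumerate}
\item $V_t=Y_t$ if $C_t=1$, and $V_t=*$ otherwise;
\item $\Pr[C_t=1]=p$, and $C_t$ is independent of $(X,V_{<t},Y_t)$.
\end{enumerate}
Given $X$, these variables are independent of the test outcomes and of all blocks that the responder does not hold.
\end{definition}

\begin{lemma}[Doubling]
\label{lem:doubling}
Let $0<p\le1/2$ and let $r\ge1$ be an integer. Given a $p$-responder with potential answers $Y$, there is a $2p$-responder that holds at most $r^2$ additional blocks and whose potential answers $Y'$ satisfy
\[
\dist(Y,Y')^2\le\frac1r\sum_{t=1}^m\big(H(Y_t)+2H(Y'_t)\big).
\]
\end{lemma}

\begin{figure}[h]
\begin{mdframed}
\textbf{Setup.} Keep the given $p$-responder. Prepare $r$ registers with $\kappa$ fresh blocks each.

\smallskip
\noindent\textbf{Round $t$.}
\begin{enumerate}
\item Read $U_t$. Let $F_t=(U_{\le t},V_{<t})$, where $V_{<t}$ are the symbols emitted so far by the given responder.
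\item Independently draw a uniform index $i_t\in[r]$ and a coin $C'_t$ with $\Pr[C'_t=1]=2p$.
\item If $C'_t=1$, apply the L\"uders instrument of $D_t^{F_t}$ to register $i_t$, append the outcome to that register, and emit the outcome. Otherwise emit $*$.
\item Append $*$ to every register that was not measured in this round.
\item Pass $U_t$ to the given responder and store its symbol $V_t$.
\end{enumerate}
\end{mdframed}
\caption{The $2p$-responder. The number $\kappa$ and the POVMs $D_t^f$ are chosen in the proof of Lemma~\ref{lem:doubling}.}
\label{fig:doubling}
\end{figure}

\begin{proof}
We use the procedure in Figure~\ref{fig:doubling}. Let $W$ consist of $X$, all coins and potential answers of the given responder, and all test outcomes. Then $F_t$ and $V_t$ are functions of $W$. Nothing read from the new registers is passed to the given responder. Conditioned on $W$, the new blocks therefore start as independent copies of $\omega_X$.

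\paragraph{Choosing the size of a register.}
Let $Q^k$ denote $k$ fresh blocks. The quantity $\sum_tH(Y_t\mid Q^kF_t)$ lies between $0$ and $\sum_tH(Y_t)$ for every $k$. Hence some $\kappa\in\{0,\ldots,r-1\}$ satisfies
\begin{equation}
\label{eq:kappa}
\sum_t\Big[H(Y_t\mid Q^\kappa F_t)-H(Y_t\mid Q^{\kappa+1}F_t)\Big]\le\frac1r\sum_tH(Y_t).
\end{equation}
We fix such a $\kappa$. The registers then hold $r\kappa\le r^2$ blocks.

\paragraph{Choosing the measurements.}
A fixed register is measured in each round with probability $q=2p/r$, independently across rounds and independently of $W$. It therefore evolves as in Lemma~\ref{lem:reuse}, starting from $R_0=Q^\kappa$. All registers use the same POVMs, so they have the same joint state with $W$.

We define the POVMs by induction on $t$. Those of the earlier rounds determine the joint state of $W$ and $R_{t-1}$. Let $D_t^f$ be the POVMs that Lemma~\ref{lem:imitate} provides for $(F,Y,Z,R)=(F_t,Y_t,Z_t,R_{t-1})$. All these choices depend only on the known description of the stream and of the given responder.

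\paragraph{The potential answers.}
If $C'_t=1$, let $Y'_t$ be the measured outcome. If $C'_t=0$, draw $Y'_t$, for the analysis only, from the law that the outcome would have had given $X$, $i_t$ and the classical history so far. Under this conditioning, the law of $Y'_t$ does not depend on $C'_t$, and $C'_t$ is a fresh coin. So the new procedure satisfies Definition~\ref{def:responder} with rate $2p$.

Since $i_t$ is independent of the past, $(F_t,Z_t,Y'_t)$ has the law obtained by applying $D_t^{F_t}$ to $R_{t-1}$. As $F_t$ contains $U_t$, Lemma~\ref{lem:imitate} gives
\begin{equation}
\label{eq:cmi}
\dist(Y,Y')^2\le\sum_tI(Y_t;Z_t\mid R_{t-1}F_t).
\end{equation}

\paragraph{Bounding the effect of disturbance.}
Define
\[
e_t=H(Y_t\mid R_{t-1}F_t)-H(Y_t\mid Q^\kappa F_t).
\]
Let $R$ be either $R_0$ or $R_{t-1}$. Its state given $W$ depends only on $(X,F_t)$. By Definition~\ref{def:responder}, the coin $C_t$ is independent of $(X,F_t,Y_t)$, and hence of $(Y_t,R,F_t)$. It follows that
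\[
H(V_t\mid RF_t)=H(C_t)+p\,H(Y_t\mid RF_t).
\]
The $t$-th summand on the left of Lemma~\ref{lem:reuse} is thus $pe_t$, and the lemma yields
\begin{equation}
\label{eq:deficit}
\sum_te_t\le\frac qp\sum_tH(Y'_t)=\frac2r\sum_tH(Y'_t).
\end{equation}

Finally, the pair $(Z_t,R_{t-1})$ can be produced from $Q^{\kappa+1}$ by a channel controlled by $F_t$. The channel measures the last block with $T^{U_t}$ and runs the other blocks through the first $t-1$ rounds. By data processing,
\begin{align*}
I(Y_t;Z_t\mid R_{t-1}F_t)&=H(Y_t\mid R_{t-1}F_t)-H(Y_t\mid Z_tR_{t-1}F_t)\\
&\le e_t+H(Y_t\mid Q^\kappa F_t)-H(Y_t\mid Q^{\kappa+1}F_t).
\end{align*}
Summing over $t$ and applying \eqref{eq:kappa}, \eqref{eq:cmi} and \eqref{eq:deficit} completes the proof.
\end{proof}

\subsection{Answering Every Round}

\begin{theorem}[Online simulation with relative error]
\label{thm:simulation}
Let $0<\mu\le m$ and $0<\gamma\le1$. Consider a measurement stream with $\sum_t\Pr[Y_t^\star\ne\bot]\le\mu$, and set
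\[
J=\Big\lceil\log_2\frac{8m^2}{\gamma^2\mu}\Big\rceil,\qquad\ell=1+\ln\frac{m|\calY|}{\mu},\qquad r=\Big\lceil\frac{196J^2\ell}{\gamma^2}\Big\rceil .
\]
There is an online procedure that holds at most $1+Jr^2$ blocks, outputs some $Y_t\in\calY$ in every round, and satisfies $\dist(Y,Y^\star)\le\gamma\sqrt\mu$.
\end{theorem}
\begin{proof}
For $j=0,\ldots,J$, we construct a $2^{j-J}$-responder with at most $1+jr^2$ blocks whose potential answers $Y^j$ satisfy
\begin{equation}
\label{eq:induction}
\dist(Y^j,Y^\star)\le\Big(\frac12+\frac j{2J}\Big)\gamma\sqrt\mu .
\end{equation}
The responder with $j=J$ answers every round, so this proves the theorem.

\paragraph{The first responder.}
It holds one block and tosses independent coins of bias $2^{-J}$. In the first round $t$ whose coin is $1$, it measures the block with $M^{U_t}$ and emits the outcome. In later rounds whose coin is $1$, it emits $\bot$. Its potential answer $Y_t^0$ is the real or hypothetical outcome of $M^{U_t}$ on the untouched block if all earlier coins were $0$, and is $\bot$ otherwise.

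The law of $(U_t,Z_t,Y^0_t)$ is a mixture that gives weight at least $1-m2^{-J}$ to the law of $(U_t,Z_t,Y_t^\star)$. Hence
\[
\dist(Y^0,Y^\star)^2\le2m^22^{-J}\le\gamma^2\mu/4 .
\]

\paragraph{The inductive step.}
Apply Lemma~\ref{lem:doubling} to responder $j<J$. Put $\Delta=\dist(Y^j,Y^{j+1})$ and $\nu_j=\sum_t\Pr[Y^j_t\ne\bot]$. By \eqref{eq:transfer} and \eqref{eq:induction},
\[
\nu_j\le4\mu\qquad\text{and}\qquad\nu_{j+1}\le(\sqrt{\nu_j}+\Delta)^2\le8\mu+2\Delta^2 .
\]
Lemmas~\ref{lem:doubling} and~\ref{lem:rare} now give
\[
\Delta^2\le\frac\ell r\Big((\nu_j+\mu)+2(\nu_{j+1}+\mu)\Big)\le\frac\ell r\big(23\mu+4\Delta^2\big).
\]
Since $r\ge8\ell$, we obtain $\Delta^2\le46\ell\mu/r\le\gamma^2\mu/(4J^2)$. The triangle inequality proves \eqref{eq:induction} for $j+1$.
\end{proof}

\section{Online Shadow Tomography}
\label{sec:tomography}

We first solve the problem when $(\rho,E_1,\ldots,E_m)$ is drawn from a known finitely supported distribution, which we call the prior. We then remove the prior. Write $\theta_t=\tr(E_t\rho)$.

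\subsection{A Hierarchy of Correctors}

\paragraph{Parameters.}
Set
\[
K=\Big\lceil\log_2\frac{2m}{\delta}\Big\rceil,\qquad w=\Big\lceil\frac{9K}{\eps}\Big\rceil,\qquad b=w^2,\qquad h=3w .
\]
For $0\le s\le K$, let $\tau_s=(K+s)h$ and $\mu_s=m2^{-s}$.

A block consists of $b$ copies of $\rho$. The \emph{count} of an effect $E$ on a block is the number of acceptances when $\{E,I-E\}$ is measured on each copy. Let $Z_t$ and $Z'_t$ be the counts of $E_t$ on two hypothetical fresh blocks. Given the state and the effects, they are $\Bin(b,\theta_t)$ variables, independent of each other and of the algorithm.

\paragraph{The algorithm.}
Corrector $s\in\{0,\ldots,K-1\}$ receives an estimate $G_t^s\in\{0,\ldots,b\}$ of $b\theta_t$ in each round. Its measurement stream has requests $U_t=(E_t,G_t^s)$. The test is the count of $E_t$, and the target is the POVM with outcome
\begin{equation}
\label{eq:target}
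Y_t^\star=\begin{cases}Z'_t&\text{if }|Z'_t-G_t^s|>\tau_s,\\ \bot&\text{otherwise.}\end{cases}
\end{equation}
The alphabet is $\calY=\{\bot,0,\ldots,b\}$. Define $\upd(g,\bot)=g$ and $\upd(g,y)=y$ for $y\ne\bot$. The full algorithm appears in Figure~\ref{fig:main}.

\begin{figure}[h]
\begin{mdframed}
\textbf{Setup.} For $s=0,\ldots,K-1$ in order, let corrector $s$ be the procedure of Theorem~\ref{thm:simulation} for the stream \eqref{eq:target}, with $\mu=\mu_s$ and $\gamma=1/5$. Different correctors hold disjoint sets of copies.

\smallskip
\noindent\textbf{Round $t$.}
\begin{enumerate}
\item Read $E_t$ and set $G_t^0=0$.
\item For $s=0,\ldots,K-1$, send $(E_t,G_t^s)$ to corrector $s$, receive its output $y$, and set $G_t^{s+1}=\upd(G_t^s,y)$.
\item Output $a_t=G_t^K/b$.
\end{enumerate}
\end{mdframed}
\caption{Online shadow tomography for a known prior.}
\label{fig:main}
\end{figure}

\begin{lemma}[Disagreements halve]
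\label{lem:halve}
The correctors in Figure~\ref{fig:main} are well defined, and for every $0\le s\le K$,
\begin{equation}
\label{eq:invariant}
\sum_{t=1}^m\Pr\big[|Z_t-G_t^s|>\tau_s\big]\le\mu_s .
\end{equation}
\end{lemma}
\begin{proof}
The bound is trivial for $s=0$, since $\mu_0=m$. Suppose that it holds for some $s<K$, and let
\[
X=(\rho,E_1,\ldots,E_m,G_1^s,\ldots,G_m^s).
\]
The effects do not depend on any answer, and the estimates $G^s_t$ are computed from the copies held by earlier correctors. So the law of $X$ does not depend on what corrector $s$ does, and its blocks are independent copies of $\omega_X=\rho^{\otimes b}$ given $X$. For the same reason, interleaving the correctors round by round gives the same joint law as running the earlier ones to completion first. We therefore have a measurement stream. By \eqref{eq:invariant}, it satisfies $\sum_t\Pr[Y_t^\star\ne\bot]\le\mu_s$, so Theorem~\ref{thm:simulation} applies.

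Let $\mathcal B$ be the set of triples $((E,g),z,y)$ with $|z-\upd(g,y)|>\tau_{s+1}$. If $(U_t,Z_t,Y_t^\star)\in\mathcal B$, then one of the following holds:
\begin{enumerate}
\item $Y_t^\star=\bot$, so that $|Z'_t-G_t^s|\le\tau_s$ and $|Z_t-G_t^s|>\tau_s+h$;
\item $Y_t^\star=Z'_t$, so that $|Z_t-Z'_t|>\tau_{s+1}\ge Kh$.
\end{enumerate}
Apply Lemma~\ref{lem:binomial} conditionally on $X$. By \eqref{eq:invariant}, the probabilities of the first event sum to at most $\mu_s/8$. By Hoeffding's inequality, the second event has probability at most
\[
2e^{-(Kh)^2/b}=2e^{-9K^2}\le2^{-K}/8
\]
in each round, so its probabilities also sum to at most $\mu_s/8$. Hence $\sum_t\Pr[(U_t,Z_t,Y_t^\star)\in\mathcal B]\le\mu_s/4$.

The actual outputs $Y$ of corrector $s$ satisfy $\dist(Y,Y^\star)\le\sqrt{\mu_s}/5$. By \eqref{eq:transfer},
\[
\sum_t\Pr\big[|Z_t-G_t^{s+1}|>\tau_{s+1}\big]\le\Big(\frac12+\frac15\Big)^2\mu_s\le\mu_{s+1}.\qedhere
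\]
\end{proof}

\begin{proposition}[Accuracy under a known prior]
\label{prop:prior}
There is a number $n(m,\eps,\delta)=O\big(\eps^{-2}\log^{10}\frac m{\eps\delta}\big)$ with the following property. For every dimension and every prior, the algorithm in Figure~\ref{fig:main} uses at most $n(m,\eps,\delta)$ copies. With probability at least $1-\delta$ over the prior and the execution, it satisfies $|a_t-\theta_t|\le\eps$ for all $t$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:halve} and a union bound, $|Z_t-G_t^K|\le2Kh$ for all $t$, except with probability $\mu_K\le\delta/2$. By Hoeffding's inequality, $|Z_t-b\theta_t|\le Kh$ for all $t$, except with probability $2me^{-18K^2}\le\mu_K\le\delta/2$. When both statements hold,
\[
|a_t-\theta_t|\le\frac{3Kh}{b}=\frac{9K}{w}\le\eps .
\]

To count the copies, put $L=\log\frac m{\eps\delta}$. We have $K=O(L)$ and $b=O(L^2/\eps^2)$. Every application of Theorem~\ref{thm:simulation} has $m/\mu\le2^K$, $|\calY|=b+2$ and $\gamma=1/5$. Thus $J=O(L)$, $\ell=O(L)$ and $r=O(L^3)$, and each corrector holds $O(L^7)$ blocks. The total number of copies is $K\cdot O(L^7)\cdot b=O(L^{10}/\eps^2)$. None of these bounds depends on the prior or the dimension.
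\end{proof}

\subsection{Putting It Together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n=n(m,\eps/3,\delta/3)$, and let $b$ be the corresponding block size. Fix the dimension $d$. Choose a finite set $\mathcal E$ of effects such that every effect is within $\eps/3$ of a member of $\mathcal E$ in operator norm. Choose a finite set $\mathcal S$ of states such that every state is within $\min\{\eps/3,\delta/(3n)\}$ of a member of $\mathcal S$ in trace norm. Let $\mathcal X=\mathcal S\times\mathcal E^m$.

Consider the online algorithms that use $n$ copies, accept effects from $\mathcal E$, and give answers in $\{0,1/b,\ldots,1\}$. Each has a failure vector $f\in[0,1]^{\mathcal X}$, where $f(x)$ is the probability that some answer on input $x$ has error greater than $\eps/3$. The set $\mathcal F$ of failure vectors is convex, because an algorithm may begin by choosing at random between two others.

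Suppose that $\mathcal F$ is disjoint from the open convex set $\{f\in\mathbb R^{\mathcal X}:\max_xf(x)<2\delta/3\}$. Then a hyperplane separates the two sets. The second set is unbounded below in each coordinate, so the normal vector can be taken to be a probability distribution $\pi$ on $\mathcal X$, with $\sum_x\pi(x)f(x)\ge2\delta/3$ for all $f\in\mathcal F$. This contradicts Proposition~\ref{prop:prior} for the prior $\pi$. Hence some algorithm fails with probability less than $2\delta/3$ on every input in $\mathcal X$.

On a general input, round each arriving $E_t$ to a nearest $\widetilde E_t\in\mathcal E$ and run this algorithm. Let $\widetilde\rho\in\mathcal S$ be nearest to $\rho$. Replacing $\rho^{\otimes n}$ by $\widetilde\rho^{\otimes n}$ changes the probability of any event by at most $n\|\rho-\widetilde\rho\|_1\le\delta/3$. Moreover, $|\tr(E_t\rho)-\tr(\widetilde E_t\widetilde\rho)|\le2\eps/3$ for every $t$. All answers are therefore within $\eps$ of $\tr(E_t\rho)$ with probability at least $1-\delta$.
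\end{proof}

\section{Analysts with Bounded Adaptivity}

We deduce Corollary~\ref{cor:adaptive} by a union bound over the possible sequences, as in description-length arguments for adaptive data analysis~\cite{DFHPRR15}.

\begin{proof}[Proof of Corollary~\ref{cor:adaptive}]
Let $k$ be the least odd integer with $k\ge8\ln(2^\beta/\delta)$. Run $k$ independent instances of the algorithm of Theorem~\ref{thm:main}, each with failure probability $1/4$, and output the median of their answers in each round. This uses the stated number of copies. On a fixed sequence of effects, some median can be inaccurate only if at least half of the instances fail. By Hoeffding's inequality, this has probability at most $e^{-k/8}\le2^{-\beta}\delta$.

Now fix $\rho$ and the coins of the analyst. Consider a transcript $(E_1,a_1,\ldots,E_m,a_m)$ that is consistent with the analyst's rule. The algorithm is online, so the probability of this transcript equals the probability of the answers $a_1,\ldots,a_m$ on the fixed sequence $E_1,\ldots,E_m$. For each of the at most $2^\beta$ possible sequences, the transcripts with an inaccurate answer thus have total probability at most $2^{-\beta}\delta$. Summing over the sequences and averaging over the analyst's coins proves the corollary.
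\end{proof}

\end{document}
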